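# Smooth bump functions without smooth norms on separable Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable Banach space that has a Lipschitz $C^\infty$ bump function but no equivalent $C^2$ norm. It has no twice Gâteaux differentiable norm either, and no norm with locally uniformly continuous derivative. So, for every $k\in\{2,3,\dots,\infty\}$, a $C^k$ bump on a separable space does not imply a $C^k$ norm. We also construct a separable superreflexive space that has a separating polynomial of degree four but no equivalent $C^4$ norm.

## 1. Introduction

All spaces are real and all polynomials are continuous. A *bump* is a nonzero function with bounded support. A norm is $C^k$ if it is $k$ times continuously Fréchet differentiable away from $0$. A polynomial $P$ is *separating* if $P(0)=0$ and $\inf_{\|x\|=1}P(x)>0$.

A $C^k$ norm gives a $C^k$ bump. The converse is a basic question of renorming theory.

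> **Problem.** Let $2\le k\le\infty$. Does every separable Banach space with a $C^k$ bump admit an equivalent $C^k$ norm?

It is recorded as open, for example, in the introduction of Haydon's paper [9]. See [3] for background.

### Previous results

- For $k=1$ the answer is yes. On a separable space, both properties are equivalent to separability of the dual [3, Chapter II].
- Haydon [10] showed that there are nonseparable spaces with a $C^\infty$ bump and no Gâteaux differentiable norm. These fail at first order, which cannot happen in a separable space.
- Suppose that $X$ has a $C^2$ bump and does not contain $c_0$. By Fabian, Whitfield and Zizler ([5]; see also [3, Section V.3]), $X$ is superreflexive and has a norm whose derivative is Lipschitz on the sphere. If $X$ is separable, it also has a twice Gâteaux differentiable norm [12].
- By work of Deville, a space without $c_0$ has a $C^\infty$ bump exactly when it has a separating polynomial [3, Chapter V]. Under a weak continuity hypothesis, the convex envelope of a homogeneous separating polynomial is smooth in an asymptotic sense (Gonzalo, Jaramillo and Yáñez [7]).
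- Hájek and Talponen [8] proved that if a separable space has one $C^k$ norm, then every equivalent norm is a limit of $C^k$ norms.

To my knowledge, no separable counterexample was known for any $k$.

### New results

A function $f$ has a *Taylor expansion of order $k$* at $x$ if
$$f(x+h)=f(x)+T_1(h)+\dots+T_k(h)+o(\|h\|^k),$$
where $T_j$ is a $j$-homogeneous polynomial. It has a *directional expansion of order two* at $x$ if there are such $T_1,T_2$ with
$$f(x+th)=f(x)+tT_1(h)+t^2T_2(h)+o(t^2)\qquad\text{for each fixed }h.$$
The latter is weaker than twice Gâteaux differentiability at $x$.

**Theorem A.** *There is a separable Banach space $X$ with a Lipschitz $C^\infty$ bump and the following property. For every equivalent norm $N$ on $X$ there is a point $x\ne0$ such that*

1. *$N$ has no directional expansion of order two at $x$;*
2. *$N$ does not have a uniformly continuous derivative on any neighbourhood of $x$.*

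Thus the Problem has a negative answer for every $2\le k\le\infty$. By the results above, such a space must contain $c_0$. For $k\ge4$ the answer is negative even without $c_0$.

**Theorem B.** *Let $0<\varepsilon\le1$. There are a separable superreflexive space $Y$ and a $4$-homogeneous polynomial $P$ on $Y$ with*
$$P(x)\le\|x\|^4\le(1+\varepsilon)^2P(x),$$
*such that every equivalent norm on $Y$ fails to have a Taylor expansion of order $4$ at some nonzero point. In particular, $Y$ has a separating polynomial and a $C^\infty$ bump, but it has no $C^4$ norm and no convex separating polynomial of any degree.*

Degree four is the least possible. The even part of a separating polynomial of degree at most three is the square of an equivalent Hilbert norm.

Theorem B rests on a finite-dimensional result. For the approximation of norms by roots of forms, convex or not, see [1].

**Theorem C.** *Let $0<\varepsilon\le1$ and $K\ge1$. There are a finite-dimensional normed space $V$ and a quartic form $P$ on $V$, which is a sum of squares of quadratic forms, such that $P\le\|\cdot\|^4\le(1+\varepsilon)^2P$ and no convex quartic form $H$ satisfies $P\le H\le KP$.*

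I do not settle the Problem restricted to superreflexive spaces when $k=2$ or $k=3$.

### Method

The key idea comes from Deville, Gonzalo and Jaramillo [4, Theorems 1.1, 1.6 and 3.2]. They apply Stegall's variational principle to a smooth function minus a convex one. At the resulting minimum point, the Taylor polynomial must be large on the distant blocks of a sum of finite-dimensional spaces. They use this to rule out smooth bumps.

We apply the argument to a power of a norm. The relevant Taylor term then inherits convexity as well as the lower bound. We build spaces in which a polynomial with that lower bound exists, which gives a bump, but no convex one does.

We use Stegall's principle in the following standard form ([14]; for coercive functions see [13, Chapter 5]).

**Variational principle.** *Let $Z$ be reflexive and let $\Gamma\subset Z$ be nonempty and norm closed. Let $\varphi:\Gamma\to\mathbb R$ be continuous, with $\varphi(z)\ge a\|z\|-b$ for some $a>0$ and $b\in\mathbb R$. Then $\varphi+\ell$ attains its minimum on $\Gamma$ for some $\ell\in Z^*$.*

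Neither $\Gamma$ nor $\varphi$ needs to be convex. For a homogeneous polynomial $T$ we write $\|T\|=\sup_{\|h\|\le1}|T(h)|$.

## 2. Proof of Theorem A

### 2.1. The blocks

For $n\ge1$ put $m=2n$, and let $M_n$ be the space of real $m\times m$ matrices. Define
$$\alpha(a)=\max_i\frac1m\sum_j|a_{ij}|,\qquad \beta(b)=\frac1m\sum_i\max_j|b_{ij}|,\qquad \langle a,b\rangle=\frac1{m^2}\sum_{i,j}a_{ij}b_{ij}.$$
Write $|c|_2=\langle c,c\rangle^{1/2}$ and $|c|_\infty=\max_{i,j}|c_{ij}|$. Then $|\langle a,b\rangle|\le\alpha(a)\beta(b)$.

Let $E_n=M_n\times M_n$, and put
$$\|(a,b)\|=\max\{\alpha(a),\beta(b)\},\qquad q(a,b)=\langle a,b\rangle,\qquad Jc=(c,c).$$
The form $q$ is indefinite. (Quadratic forms that are not dominated by positive ones are studied in [11].) Since $q(Jc)=|c|_2^2$, we have
$$|c|_2\le\|Jc\|\le|c|_\infty. \tag{1}$$

Define two seminorms on $E_n$:
$$d(u)=\inf_{c\in M_n}\|u-Jc\|,\qquad g(u)=\inf_{c\in M_n}\big(|c|_2+\|u-Jc\|\big).$$
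Both are at most $\|u\|$. By (1) and the triangle inequality, $g(Jc)=|c|_2$. So $q=g^2$ on $JM_n$.

**Lemma 1.** *For $u\in E_n$ we have $|q(u)-g(u)^2|\le6\|u\|\,d(u)$.*

*Proof.* Both $f=q$ and $f=g^2$ satisfy
$$|f(u)-f(v)|\le(\|u\|+\|v\|)\|u-v\|.$$
Take $v\in JM_n$ nearest to $u$. Then $\|u-v\|=d(u)$, $\|v\|\le2\|u\|$ and $q(v)=g(v)^2$. ∎

### 2.2. The space

For $0<\theta<1$ and a real sequence $t$, consider the Marcinkiewicz norm
$$[t]_\theta=\sup\Big\{|I|^{\theta-1}\sum_{n\in I}|t_n| : I\subset\mathbb N\text{ finite and nonempty}\Big\}.$$
Let $\mathfrak m_\theta$ be the closure of the finitely supported sequences in this norm. The decreasing rearrangement $t^*$ of $|t|$ satisfies $t_k^*\le k^{-\theta}[t]_\theta$. Since $\sum_k k^{-7/6}\le7$, the rearrangement and Cauchy–Schwarz inequalities give
$$\sum_n|s_nt_n|\le7[s]_{1/2}[t]_{2/3},\qquad [t]_{1/2}\le\|t\|_{\ell_2}. \tag{2}$$

For $x=(x_n)\in\prod_nE_n$ put
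$$w(x)=\max\Big\{\big[(\|x_n\|)_n\big]_{1/2},\ \big[(d(x_n))_n\big]_{2/3}\Big\},$$
$$\|x\|_X=\max\Big\{w(x),\ \Big(\sum_ng(x_n)^2\Big)^{1/2}\Big\}.$$
The sequences of finite norm form a Banach space. Let $X$ be the closure in it of the finitely supported sequences. Then $X$ is separable, and each $E_n$ sits isometrically in $X$ as the $n$-th block.

By Lemma 1 and (2), the series $Q(x)=\sum_nq(x_n)$ converges absolutely on $X$, and
$$\Big|Q(x)-\sum_ng(x_n)^2\Big|\le42\,w(x)^2. \tag{3}$$
In particular, $Q$ is a continuous quadratic form on $X$.

### 2.3. The bump

We smooth $w$ by locally finite sums, a device that goes back to Kuiper's smooth norm on $c_0$ (see [2]).

**Lemma 2.** *There is a continuous norm $\nu$ on $X$, of class $C^\infty$ on $X\setminus\{0\}$, with $w/5\le\nu\le2w$.*

*Proof.* Fix a convex nondecreasing $C^\infty$ function $\chi$ on $\mathbb R$ with
$$(s-2)_+\le\chi(s)\le(s-1)_+ .$$
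A mollification of $(s-3/2)_+$ will do. For nonnegative $t\in\mathfrak m_\theta$ put
$$\sigma_{\theta,k}(t)=\frac1k\sum_n\chi(k^\theta t_n),\qquad \sigma_\theta(t)=\sum_{k\ge1}\chi\big(\sigma_{\theta,k}(t)\big).$$
We record three facts.

(a) *If $[t]_\theta\le1$, then $\sigma_{\theta,k}(t)\le[t]_\theta$ for all $k$, and so $\sigma_\theta(t)=0$.* Indeed, $k^\theta t_j^*\le1$ for $j\ge k$. Hence $\sigma_{\theta,k}(t)\le k^{\theta-1}\sum_{j\le k}t_j^*$.

(b) *If $\sigma_\theta(t)\le1$, then $[t]_\theta\le5$.* Indeed, for every $k$,
$$k^{\theta-1}\sum_{j\le k}t_j^*-2\le\sigma_{\theta,k}(t)\le3.$$

(c) *Near any $t^0$, only finitely many pairs $(k,n)$ contribute to $\sigma_\theta$.* Choose $n_0$ so that the tail of $t^0$ beyond $n_0$ has norm less than $1/4$. If $[t-t^0]_\theta<1/4$, then (a), applied to the tail of $t$, gives
$$\sigma_{\theta,k}(t)\le k^{\theta-1}n_0\big([t^0]_\theta+1\big)+\tfrac12 .$$
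This is at most $1$ for all large $k$, uniformly in $t$. For the finitely many remaining $k$, the inner sums have finitely many nonzero terms on a smaller neighbourhood. This is because $t_n^0\to0$ and $[\cdot]_\theta$ dominates the supremum norm.

Every norm on a finite-dimensional space can be approximated by $C^\infty$ norms. Apply this to $E_n$ and to $E_n/JM_n$. We obtain seminorms $e_n,d_n$ on $E_n$, each $C^\infty$ where it is nonzero, with $\|\cdot\|\le e_n\le2\|\cdot\|$ and $d\le d_n\le2d$. Put
$$\sigma(x)=\sigma_{1/2}\big((e_n(x_n))_n\big)+\sigma_{2/3}\big((d_n(x_n))_n\big).$$

The function $\sigma$ is even and convex. The two sequences in its definition depend continuously on $x$, in $\mathfrak m_{1/2}$ and $\mathfrak m_{2/3}$ respectively. Since $\chi$ vanishes near $0$, (c) shows that $\sigma$ is $C^\infty$. By (a) and (b),
$$\{w\le1/2\}\subset\{\sigma\le1\}\subset\{w\le5\}.$$

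Let $\nu$ be the Minkowski functional of $\{\sigma\le1\}$. It has the stated bounds, and $\sigma(x/\nu(x))=1$ for $x\ne0$. If $\sigma(y)=1$, convexity gives $\sigma'(y)y\ge\sigma(y)-\sigma(0)=1$. By the implicit function theorem, $\nu$ is $C^\infty$ away from $0$. ∎

Put $R=Q+1100\,\nu^2$. By (3) and Lemma 2,
$$\|x\|_X^2\le R(x)\le4443\,\|x\|_X^2 .$$
The function $R$ is $C^\infty$ away from $0$ and Lipschitz on bounded sets. Take $\psi\in C^\infty(\mathbb R)$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Then $\psi\circ R$ is a Lipschitz $C^\infty$ bump on $X$.

### 2.4. Choosing the point

Let $N$ be an equivalent norm on $X$, and put $F=N^2$. After scaling, assume $F\ge2\|\cdot\|_X^2$.

Let $Z$ be the $\ell_2$-sum of the spaces $(M_n,|\cdot|_\infty)$. It is reflexive. Since $d$ vanishes on $JM_n$, (1) and (2) show that $Jc=(Jc_n)_n$ defines an operator $J:Z\to X$ with
$$\sum_n|c_n|_2^2\le\|Jc\|_X^2\le\|c\|_Z^2 .$$

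Let $\Gamma_n$ be the set of matrices $a\in M_n$ such that at least half of the entries of $a$ have modulus at least $|a|_\infty/2$. This set is closed and contains $0$. On it, $|a|_2^2\ge|a|_\infty^2/8$. Put
$$\Gamma=\{c\in Z: c_n\in\Gamma_n\text{ for all }n,\ \text{and every entry of }c_1\text{ equals }1\}.$$
On this nonempty closed set,
$$\varphi(c):=F(Jc)-\sum_n|c_n|_2^2\ \ge\ \sum_n|c_n|_2^2\ \ge\ \tfrac18\|c\|_Z^2 .$$

By the variational principle there are $\ell\in Z^*$ and $c\in\Gamma$ such that $c$ minimizes $\varphi+\ell$ on $\Gamma$. Put $x=Jc$, so that $x\ne0$. If $n\ge2$, $h\in M_n$ and $c_n+h\in\Gamma_n$, then minimality gives
$$F(x+Jh)-F(x)\ge|c_n+h|_2^2-|c_n|_2^2-\ell(h). \tag{4}$$

We shall test (4) on random matrices. Given a set $S$ of positions in an $m\times m$ matrix, let $\xi$ have independent uniform signs in the positions of $S$ and zeros elsewhere. Split $(\xi,0)$ into its columns $u_1,\dots,u_m$, and split $(0,\xi)$ into its rows $v_1,\dots,v_m$. By the definitions of $\alpha$ and $\beta$,
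$$J\xi=\sum_{j=1}^mu_j+\sum_{i=1}^mv_i,\qquad \|u_j\|\le\frac1m,\quad\|v_i\|\le\frac1m. \tag{5}$$
The $u_j$ are independent and symmetric. So are the $v_i$.

### 2.5. Proof of assertion 1

Suppose that $N$ has a directional expansion of order two at $x$. Then so does $F$. Its quadratic term $T$ is nonnegative, because $F$ is convex. Hence $T(u+v)\le2T(u)+2T(v)$, and (5) gives, for every $S$,
$$\mathbb E\,T(J\xi)\le2\sum_j\mathbb E\,T(u_j)+2\sum_i\mathbb E\,T(v_i)\le\frac{4\|T\|}m. \tag{6}$$

Fix $n\ge2$. Order the entries of $c_n$ by decreasing modulus, and let $S$ consist of the last $m^2/2$ positions. We claim that $c_n+t\xi\in\Gamma_n$ for all small $|t|$ and all choices of signs. There are three cases.

- If $c_n=0$, the claim is clear.
- Suppose that all entries in $S$ have modulus less than $|c_n|_\infty$. A small perturbation on $S$ then changes neither the maximum nor the entries outside $S$. Those entries have modulus at least $|c_n|_\infty/2$.
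- Otherwise, all entries outside $S$ have modulus $|c_n|_\infty>0$, and $|t|\le|c_n|_\infty$ suffices.

Averaging (4) with $h=t\xi$ therefore gives
$$\mathbb E\,F(x+tJ\xi)-F(x)\ge t^2/2$$
for small $t$. The matrix $\xi$ takes finitely many values and has mean zero. Dividing by $t^2$ and letting $t\to0$, we obtain $\mathbb E\,T(J\xi)\ge1/2$. For large $n$ this contradicts (6).

### 2.6. Proof of assertion 2

Suppose that $N$ has a uniformly continuous derivative near $x$. Then so does $F$, on some ball $B(x,r)$. Hence there is a nondecreasing function $\omega$ with $\omega(0+)=0$ such that
$$F(y+h)\le F(y)+F'(y)h+\|h\|\,\omega(\|h\|)\qquad\text{whenever }y,\,y+h\in B(x,r). \tag{7}$$

Fix $t=r/4$, and let $S$ be the set of all positions. Put $x^{(n)}=x-Jc_n$, so that $x^{(n)}\to x$. By (5), for large $n$ all the points $x^{(n)}+2t\sum_{j\le p}u_j$, $0\le p\le m$, lie in $B(x,r)$.

Apply (7) to each of these $m$ steps. The linear terms have mean zero by independence, so
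$$\mathbb E\,F\Big(x^{(n)}+2t\sum_ju_j\Big)\le F(x^{(n)})+2t\,\omega(2t/m).$$
The same bound holds with the $v_i$ in place of the $u_j$. The point $x^{(n)}+tJ\xi$ is the midpoint of the two resulting points. By convexity,
$$\limsup_{n\to\infty}\mathbb E\,F(x^{(n)}+tJ\xi)\le F(x).$$

On the other hand, $t\xi\in\Gamma_n$. So (4), with $h=t\xi-c_n$, gives
$$\mathbb E\,F(x^{(n)}+tJ\xi)\ge F(x)+t^2-|c_n|_2^2+\ell(c_n).$$
The right side tends to $F(x)+t^2$. This contradiction completes the proof of Theorem A. ∎

## 3. Proof of Theorem C

In this section $|\cdot|$ and $\langle\cdot,\cdot\rangle$ are the Euclidean norm and inner product. We write $y_+$ and $y_-$ for the coordinatewise positive and negative parts of a vector $y$.

### 3.1. Random projections

The next lemma is a standard net argument. It is suggested by Voiculescu's norm estimate for sums of free random variables [15]. The essential point is that $r$ does not depend on $k$.

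**Lemma 3.** *For every $0<\eta\le1$ there is an integer $r=r(\eta)\ge2$ with the following property. Let $D\ge k\ge1$ be integers, with $D$ divisible by $r$. Then there are orthogonal projections $\Pi_1,\dots,\Pi_k$ of rank $D/r$ on $\mathbb R^D$ such that the map*
$$y(x)=\Big(|\Pi_ix|^2-\frac{|x|^2}r\Big)_{i=1}^k$$
*satisfies $|y(x)|\le80|x|^2$ and $|y(x)_-|\le\eta|x|^2$ for all $x$.*

*Proof.* Choose the $\Pi_i$ independently, with the rotation invariant distribution. Fix a unit vector $x$. The variables $y_i(x)$ are independent. Each is distributed as $|\Pi\vartheta|^2-1/r$, where $\Pi$ is a fixed projection of rank $D/r$, $\gamma$ is a standard Gaussian vector, and $\vartheta=\gamma/|\gamma|$. Moreover,
$$D\big(|\Pi\vartheta|^2-1/r\big)=\mathbb E\big(|\Pi\gamma|^2-D/r\ \big|\ \vartheta\big).$$
By Jensen's inequality,
$$\mathbb E\,e^{sDy_i(x)}\le\big(e^{-s}(1-2s)^{-1/2}\big)^{D/r}\le e^{2Ds^2/r}\qquad(-\infty<s\le1/4).$$

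Let $c\in\mathbb R^k$ with $|c|\le1$. Markov's inequality, applied to $e^{\pm D\langle c,y(x)\rangle/4}$, gives
$$\mathbb P\big(|\langle c,y(x)\rangle|>20\big)\le2e^{-39D/8}. \tag{8}$$
If also $c\ge0$, we may apply it to $e^{-sD\langle c,y(x)\rangle}$ with $s=r\eta/8$. This gives
$$\mathbb P\big(\langle c,y(x)\rangle<-\eta/2\big)\le e^{-Dr\eta^2/32}. \tag{9}$$

Every subset of the unit ball of $\mathbb R^j$ contains a $\delta$-net with at most $(1+2/\delta)^j$ points. Put
$$M=\max_{|c|\le1,\ |x|=1}|\langle c,y(x)\rangle|=\max_{|c|\le1}\Big\|\sum_ic_i(\Pi_i-I/r)\Big\|.$$
Take a $1/2$-net for $c$ and a $1/4$-net for $x$. Then $M$ is at most four times the maximum over these nets. By (8),
$$\mathbb P(M>80)\le2\cdot45^De^{-39D/8}\le2e^{-D}.$$

Now take $\delta$-nets, with $\delta=\eta/480$, in $\{c\ge0:|c|\le1\}$ and in the unit sphere of $\mathbb R^D$. Choose $r\ge2$, depending only on $\eta$, so that
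$$(1+2/\delta)^2e^{-r\eta^2/32}\le e^{-1}.$$
By (9), with probability at least $1-e^{-D}$ we have $\langle c,y(x)\rangle\ge-\eta/2$ on these nets.

Since $D\ge2$, we have $3e^{-D}<1$. So some choice of projections satisfies both this bound and $M\le80$. For that choice,
$$\langle c,y(x)\rangle\ge-\eta/2-3M\delta\ge-\eta$$
for all $c\ge0$ with $|c|\le1$ and all unit vectors $x$. This says that $|y(x)_-|\le\eta$. ∎

### 3.2. The form and the norm

Fix an integer $L>25640K$. Put $\eta_1=1$, and define recursively
$$r_l=r(\varepsilon\eta_l)\quad(1\le l\le L),\qquad \eta_l=\frac1{L\max_{j<l}r_j}\quad(2\le l\le L).$$
Next choose an integer $k\ge(80\max_lr_l)^2$. Finally choose $D$, divisible by every $r_l$, with $D\ge2k/\eta_l^2$ for every $l$.

For each $l$, apply Lemma 3 with $\eta=\varepsilon\eta_l$. This gives projections $\Pi_{l,1},\dots,\Pi_{l,k}$ and a quadratic map $y^l:\mathbb R^D\to\mathbb R^k$. On $V=(\mathbb R^D)^L$ put
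$$s(x)=\sum_l\eta_l|x_l|^2,\qquad y(x)=\sum_ly^l(x_l),\qquad P(x)=s(x)^2+|y(x)|^2 .$$
By the lemma,
$$|y(x)_-|\le\varepsilon\,s(x). \tag{10}$$

Define
$$\|x\|^2=\varepsilon s(x)+\big(s(x)^2+|y(x)_+|^2\big)^{1/2}.$$
This is the maximum of the quadratic forms $(\varepsilon+c_0)s(x)+\langle c,y(x)\rangle$ over all $c_0\ge0$ and $c\ge0$ with $c_0^2+|c|^2\le1$. By (10), each of these forms is nonnegative. Thus $\|\cdot\|$ is a maximum of seminorms. It is a norm because $s$ is positive definite. Using (10) again,
$$\sqrt{P(x)}\le\|x\|^2\le(1+\varepsilon)\sqrt{P(x)}.$$

### 3.3. No convex quartic is comparable to $P$

Suppose that $H$ is a convex quartic form with $P\le H\le KP$. Let $A$ be its symmetric $4$-linear form. Convexity gives $A(u,u,v,v)\ge0$ for all $u,v$.

There is a bilinear form $B$ on the symmetric matrices over $V$ with
$$B(uu^{\mathsf T},vv^{\mathsf T})=A(u,u,v,v).$$
By the spectral theorem, $B$ is nonnegative on pairs of positive semidefinite matrices. On such pairs it is therefore monotone in each argument, for the semidefinite order $\preceq$.

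Regard $\Pi_{l,i}$ as acting on the $l$-th summand of $V$, and let $I_l$ be the projection onto that summand. Put
$$\tau_l=\frac1DI_l,\qquad \Sigma_{l,i}=\frac{r_l}D\,\Pi_{l,i}.$$
Then
$$\Sigma_{l,i}\preceq r_l\tau_l,\qquad \frac1k\sum_i\Sigma_{l,i}\preceq2\tau_l. \tag{11}$$
The second inequality holds because, for $z\in\mathbb R^D$,
$$\frac1k\sum_i|\Pi_{l,i}z|^2\le\Big(\frac1{r_l}+\frac{80}{\sqrt k}\Big)|z|^2\le\frac2{r_l}|z|^2 .$$

**The cross terms of $H$ are small.** Let $v_1,\dots,v_L$ be independent, with $v_l$ uniform on $\{\pm(\eta_lD)^{-1/2}\}^D$ in the $l$-th summand. Then $s(v_l)=1$ and $\mathbb E\,v_lv_l^{\mathsf T}=\tau_l/\eta_l$.

Since $\Pi_{l,i}$ has trace $D/r_l$, the diagonal terms in $y_i(v_l)$ cancel. So, with independent signs $\zeta_a$,
$$y_i(v_l)=\frac1{\eta_lD}\sum_{a\ne b}(\Pi_{l,i})_{ab}\,\zeta_a\zeta_b .$$
It follows that $\mathbb E\,y_i(v_l)^2\le2/(\eta_l^2D)\le1/k$. Hence $\mathbb E\,P(v_l)\le2$.

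Let $j\ne l$. The map $x\mapsto(s(x),y(x))$ is even and additive over different summands. Therefore $P(v_j\pm v_l)\le2P(v_j)+2P(v_l)$, and
$$12A(v_j,v_j,v_l,v_l)\le H(v_j+v_l)+H(v_j-v_l)\le4K\big(P(v_j)+P(v_l)\big).$$
Taking expectations gives $B(\tau_j,\tau_l)\le\frac43K\eta_j\eta_l$. For $j<l$, (11) and the choice of $\eta_l$ now give
$$\frac1k\sum_iB(\Sigma_{j,i},\Sigma_{l,i})\le2r_jB(\tau_j,\tau_l)\le\frac83Kr_j\eta_l\le\frac{3K}L. \tag{12}$$

**The lower bound $H\ge P$ forces large cross terms.** Fix $i$. Let $u_1,\dots,u_L$ be independent, with $u_l$ uniform on the Euclidean unit sphere of the range of $\Pi_{l,i}$. Then $\mathbb E\,u_lu_l^{\mathsf T}=\Sigma_{l,i}$ and $P(u_l)\le1+80^2=6401$.

The vector $u=\sum_lu_l$ satisfies
$$y_i(u)=\sum_l(1-1/r_l)\ge L/2,$$
so $H(u)\ge L^2/4$. By independence and symmetry,
$$\frac{L^2}4\le\mathbb E\,H(u)=\sum_l\mathbb E\,H(u_l)+6\sum_{j<l}B(\Sigma_{j,i},\Sigma_{l,i}).$$
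Average over $i$ and use (12). This yields $L^2/4\le6401KL+9KL$, that is, $L\le25640K$. This contradicts the choice of $L$. ∎

## 4. Proof of Theorem B

For each integer $K\ge1$, let $(V_K,P_K)$ be given by Theorem C. Choose a sequence $K(n)$ that takes every positive integer value infinitely often. Put
$$Y=\Big(\bigoplus_nV_{K(n)}\Big)_{\ell_4},\qquad P(x)=\sum_nP_{K(n)}(x_n).$$

The space $Y$ is separable and reflexive. By polarization, the symmetric $4$-linear forms of the $P_K$ are uniformly bounded. By Hölder's inequality, $P$ is then a continuous $4$-homogeneous polynomial. It satisfies $P\le\|\cdot\|^4\le(1+\varepsilon)^2P$.

With $\psi$ as in Section 2.3, $\psi\circ P$ is a $C^\infty$ bump. Since $Y$ does not contain $c_0$, it is superreflexive by the theorem of Fabian, Whitfield and Zizler quoted in the introduction. (See also [6] for spaces with separating polynomials.)

**Choosing the point.** Let $N$ be an equivalent norm on $Y$, scaled so that $F=N^4\ge2\|\cdot\|^4$. Fix a nonzero $e\in V_{K(1)}$. Apply the variational principle to $F-\|\cdot\|^4$ on the set $\{x:x_1=e\}$, and let $x\ne0$ be the resulting minimum point.

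Let $h$ lie in the $n$-th block, with $n\ge2$. Average the minimality inequalities at $x+h$ and $x-h$. The linear perturbation cancels, and we obtain
$$\frac{F(x+h)+F(x-h)}2-F(x)\ \ge\ \frac{\|x_n+h\|^4+\|x_n-h\|^4}2-\|x_n\|^4\ \ge\ \|h\|^4-\|x_n\|^4. \tag{13}$$

Suppose that $N$ has a Taylor expansion of order $4$ at $x$. Then so does $F$. Call its terms $T_1,\dots,T_4$, and fix an integer $K\ge1$ with $K\ge(1+\varepsilon)^2\|T_4\|$.

Let $\iota_j:V_K\to Y$, $j\ge1$, be the inclusions onto the successive blocks $n\ge2$ with $K(n)=K$. Define convex functions on $V_K$ by
$$f_j(h)=\frac{F(x+\iota_jh)+F(x-\iota_jh)}2-F(x).$$
For fixed $h$, as $t\to0$,
$$f_j(th)=t^2T_2(\iota_jh)+t^4T_4(\iota_jh)+o(t^4),\qquad\text{uniformly in }j. \tag{14}$$

**The quadratic term vanishes in the limit.** Since $F$ is convex, $T_2\ge0$. For a finite set $I$ of indices and independent signs $\zeta_j$,
$$\sum_{j\in I}T_2(\iota_jh)=\mathbb E\,T_2\Big(\sum_{j\in I}\zeta_j\iota_jh\Big)\le\|T_2\|\,|I|^{1/2}\|h\|^2 .$$
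So only finitely many of the numbers $T_2(\iota_jh)$ exceed any given $\delta>0$. That is, $T_2(\iota_jh)\to0$.

**The quartic term becomes convex.** Since $V_K$ is finite-dimensional, we may pass to a subsequence along which $T_4\circ\iota_j$ converges to a quartic form $H$. By (14),
$$H(h)=\lim_{t\downarrow0}\ t^{-4}\limsup_{j\to\infty}f_j(th).$$
Upper limits and pointwise limits of convex functions are convex, so $H$ is convex.

Since $\|x_n\|\to0$, (13) gives $H(h)\ge\|h\|^4\ge P_K(h)$. Also $H(h)\le\|T_4\|\,\|h\|^4\le KP_K(h)$. This contradicts Theorem C. Hence $N$ has no Taylor expansion of order $4$ at $x$.

**No convex separating polynomial.** Suppose that $p$ were a convex separating polynomial on $Y$, scaled so that $p\ge1$ on the unit sphere. Then $\{x:p(x)+p(-x)\le1\}$ would be a bounded symmetric convex neighbourhood of $0$. By the implicit function argument of Lemma 2, its Minkowski functional would be an equivalent $C^\infty$ norm. We have just shown that there is none. ∎
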